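\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{problem}{Problem}

\DeclareMathOperator{\mre}{Re}
\DeclareMathOperator{\mim}{Im}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sS}{\sigma_{\operatorname{s}}}
\newcommand{\sU}{\sigma_{\operatorname{u}}}
\newcommand{\ZZ}{\mathscr{Z}}

\begin{document}
\title[A Picard theorem for the mean counting function]{A Picard theorem for the mean counting function and zeros of Hurwitz zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

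\begin{abstract}
We prove a Picard theorem for the mean counting function of an arbitrary Dirichlet series. To the left of the abscissa of uniform convergence, a series with finite mean square takes every complex value with positive density in every vertical strip, with at most one exceptional value. Bohr and Jessen's theorem on the Riemann zeta function thus holds without any arithmetic assumption on the coefficients. An exceptional value is accounted for by a factorization which generalizes the Euler product. The method also shows that a Hurwitz zeta function with algebraic irrational parameter has $\asymp T$ zeros up to height $T$ in every substrip of $1/2<\mre s<1$.
\end{abstract}

\maketitle

\section{Introduction}
Let $f(s)=\sum_{n\geq1}c_nn^{-s}$ be a somewhere convergent, non-constant Dirichlet series, and set $\CC_\theta=\{s:\mre s>\theta\}$. We write $\sU(f)$ for the abscissa of uniform convergence and
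\[\sS(f)=\inf\Big\{\sigma:\sum_{n\geq1}|c_n|^2n^{-2\sigma}<\infty\Big\}\]
for the \emph{abscissa of square summability}. Then $\sS\leq\sU\leq\sS+1/2$. Every $f$ in a Hardy space $\mathscr{H}^p$ has $\sS(f)\leq0$ (see \cite{Bay02,BBSS19}), while $\sS(\zeta)=1/2$ and $\sU(\zeta)=1$.

For almost every completely multiplicative $\chi\in\TT^\infty$, the vertical limit function $f_\chi(s)=\sum c_n\chi(n)n^{-s}$ converges in $\CC_{\sS(f)}$. Given an open interval $I\subset(\sS(f),\infty)$, let $N_f(w,I,T)$ count, with multiplicity, the solutions of $f(s)=w$ with $\mre s\in I$ and $0<\mim s<T$. By the ergodic theorem, the \emph{unweighted mean counting function}
\[\ZZ_f(w,I)=\lim_{T\to\infty}\frac{N_{f_\chi}(w,I,T)}{T}\]
exists and has the same value for almost every $\chi$.

To the right of $\sU(f)$, this is the quantity studied by Jessen and Tornehave \cite{JT45}. In general, the measure $2\pi\ZZ_f(w,\cdot)$ is the second derivative of the Jessen function
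\[\mathscr{J}_{f-w}(\sigma)=\int_{\TT^\infty}\log|f_\chi(\sigma)-w|\,d\chi,\]
whose convexity was extended to all of $\mathscr{H}^p$ by Brevig and Perfekt \cite{BP21}. For uniformly convergent series they weighted the count by $\mre s$ and obtained a substitute for the Nevanlinna counting function. They showed that it obeys a Littlewood inequality and used it to characterize the compact composition operators with Dirichlet series symbols. See \cite{And26,BKP25,KP23} for later developments.

The Littlewood inequality bounds a counting function from above. The other half of classical value distribution theory, beginning with Picard's theorem, says that counting functions are rarely small. This paper supplies a theorem of that kind for Dirichlet series.

The model is the Riemann zeta function. Bohr and Courant \cite{BC14} proved that its values on each line in the strip $1/2<\mre s<1$ are dense in $\CC$. Bohr and Jessen \cite{BJ32} proved that it takes each value $w\neq0$ with positive density in every substrip (see also \cite{BJ48}). These results, and their many extensions through universality, rest on writing the function or its logarithm in terms of sums of independent random variables. Our first main result shows that no such structure is needed.

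\begin{theorem}\label{thm:picard}
Let $f$ be a Dirichlet series with $\sS(f)<\sU(f)$.
\begin{enumerate}
\item[(i)] For every $w\in\CC$, with at most one exception, we have $\ZZ_f(w,I)>0$ for every non-empty open interval $I\subset(\sS(f),\sU(f))$.
\item[(ii)] For every $\sigma\in(\sS(f),\sU(f))$, the essential range of $\chi\mapsto f_\chi(\sigma)$ is $\CC$.
\end{enumerate}
\end{theorem}

In other words, $\mathscr{J}_{f-w}$ is strictly convex between the two abscissas for all $w$ but one. The statement cannot be improved: $w=0$ is exceptional for $\zeta$, and in a closed strip to the right of $\sU(f)$ all large values are omitted. The closest earlier result that we know for general coefficients is due to Brevig and Kouroupis \cite{BK24}. They showed that a Dirichlet series which continues analytically to a whole half-plane, and omits two values there, converges uniformly in every smaller half-plane. In Theorem~\ref{thm:picard} the strip may be arbitrarily thin, and nothing is assumed about the values taken outside it.

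Our second main result describes exactly how a value can be exceptional.

\begin{theorem}\label{thm:factor}
Let $f$ be a non-constant Dirichlet series and let $I=(a,b)$, where $\sS(f)\leq a<b$. The following are equivalent:
\begin{enumerate}
\item[(i)] $\ZZ_f(0,I)=0$.
\item[(ii)] $f=Be^g$ for Dirichlet series $B$ and $g$ such that $\sU(B)\leq a$, $\sS(g)\leq a$, and $B$ has no zeros with real part in $I$.
\end{enumerate}
\end{theorem}

For $f=\zeta$ we may take $B=1$ and $g=\log\zeta$. The theorem says that this is, up to a uniformly convergent factor, the only way for a strip to be free of zeros on average.

Both results pass from the vertical limits to $f$ itself under a classical hypothesis.

\begin{definition}
Let $\theta\geq\sS(f)$. We say that $f$ has \emph{finite mean square} in $\CC_\theta$ if it continues meromorphically to $\CC_\theta$ with finitely many poles, grows at most polynomially in each closed vertical strip of $\CC_\theta$, and satisfies $\int_{-T}^T|f(\sigma+it)|^2\,dt\ll_\sigma T$ for $T\geq1$ on each line $\sigma>\theta$ that contains no pole.
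\end{definition}

\begin{corollary}\label{cor:itself}
Suppose that $f$ has finite mean square in $\CC_\theta$. For every $w\in\CC$, with at most one exception,
\[N_f(w,(a,b),T)\asymp T\qquad\text{whenever }\theta<a<b\leq\sU(f).\]
Moreover, $\{f(\sigma+it):t\in\mathbb{R}\}$ is dense in $\CC$ for every $\theta<\sigma<\sU(f)$.
\end{corollary}

Some growth hypothesis is needed here, since $\zeta$ takes each value only finitely often in $-1<\mre s<-1/2$.

Our method also gives a way to rule out the exceptional value. We apply it to the Lerch zeta function
\[L(\lambda,\alpha,s)=\sum_{n=0}^\infty\frac{e^{2\pi i\lambda n}}{(n+\alpha)^s},\qquad\lambda\in\mathbb{R},\quad0<\alpha\leq1,\]
which for $\lambda=0$ is the Hurwitz zeta function. When $\alpha\neq1/2,1$, the latter has zeros in $\CC_1$. This is due to Davenport and Heilbronn \cite{DH36} for rational and transcendental $\alpha$, and to Cassels \cite{Cas61} for algebraic irrational $\alpha$. In the first two cases it also has $\asymp T$ zeros in every substrip of $1/2<\mre s<1$, by work of Voronin, Gonek and Bagchi \cite{Bag81,Gon79,KV92}.

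The algebraic irrational case of this last statement is a long-standing problem, and would follow from Gonek's conjecture that universality persists for such $\alpha$. The difficulty is that the numbers $n+\alpha$ may satisfy multiplicative relations over which there is little control. Sourmelidis and Steuding \cite{SS22} and Mine \cite{Min23} have obtained approximation theorems in which $\alpha$ is restricted in terms of the approximation problem. We settle the question of zeros for every $\alpha$.

\begin{theorem}\label{thm:lerch}
Let $0<\alpha\leq1$ be algebraic and let $\lambda$ be real. Suppose that they are not both rational, and set $f(s)=L(\lambda,\alpha,s)$. Then
\[N_f(w,(a,b),T)\asymp T\]
for every $w\in\CC$ and all $1/2<a<b\leq1$. The values of $f$ on each line $\mre s=\sigma$, $1/2<\sigma<1$, are dense in $\CC$.
\end{theorem}

This leaves out only classical cases. For transcendental $\alpha$ the function is universal \cite{LG02}, and for rational $\lambda$ and $\alpha$ it is a combination of Dirichlet $L$-functions. Zeros of combinations of Euler products have been found in increasing generality in \cite{BT14,LNP17,Rig16,SW09}, using orthogonality relations between the coefficients. Our final result requires only that two of the products differ enough.

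\begin{theorem}\label{thm:combination}
Let $L_j(s)=\sum c_j(n)n^{-s}$, $1\leq j\leq r$, have multiplicative coefficients satisfying $c_j(n)\ll_\varepsilon n^\varepsilon$ for every $\varepsilon>0$, and let $P_j$ be Dirichlet polynomials. Suppose that no non-empty subsum of $f=\sum_jP_jL_j$ vanishes identically. If $a>1/2$ and
\[\sum_p|c_i(p)-c_j(p)|\,p^{-a}=\infty\]
for some $i$ and $j$, then $\ZZ_f(0,(a,b))>0$ for every $b>a$.
\end{theorem}

All four theorems rest on one observation, Theorem~\ref{thm:rigid}. If almost every $f_\chi$ is free of zeros in a strip, then ergodicity assigns to each prime a winding number, and only finitely many of these are non-zero. The remaining primes can therefore be moved from the unit circle into the unit disc without creating zeros. This turns a statement about a random analytic function into one about absolutely convergent series on a polydisc, where the inequalities of Schottky and Borel--Carath\'eodory apply.

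\subsection*{Organization}
Section~\ref{sec:prelim} sets up a framework covering both ordinary and Hurwitz series, and relates a series to its vertical limits. Section~\ref{sec:winding} contains the winding number argument. In Section~\ref{sec:picard} we prove Theorem~\ref{thm:factor} and then Theorem~\ref{thm:picard}. Theorems~\ref{thm:lerch} and~\ref{thm:combination} are proved in Section~\ref{sec:noexception}, and Section~\ref{sec:further} lists some open problems.

\section{Preliminaries}\label{sec:prelim}
Fix $\alpha\in(0,1]$ which is either $1$ or an algebraic irrational, and set
\[\Lambda=\{1\}\cup\{n+\alpha:n\geq0\}.\]
In this section and the next, we consider non-constant series $f(s)=\sum_{\gamma\in\Lambda}c_\gamma\gamma^{-s}$ with $\sS(f)<\infty$, where $\sS$ is defined as before. Ordinary Dirichlet series correspond to $\alpha=1$.

Let $\Omega$ be the compact dual of the multiplicative group generated by $\Lambda$. Thus $\Omega=\TT^\infty$ when $\alpha=1$. Probabilities and the expectation $\EE$ refer to Haar measure on $\Omega$. The characters $\chi_t(\gamma)=\gamma^{-it}$ are equidistributed in $\Omega$ by Weyl's criterion, and the flow $\chi\mapsto\chi\chi_t$ is ergodic.

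The functions $\chi\mapsto\chi(\gamma)$ are orthonormal. By the Rademacher--Menshov theorem, $f_\chi(s)=\sum c_\gamma\chi(\gamma)\gamma^{-s}$ therefore converges in $\CC_{\sS(f)}$ almost surely, and $f_{\chi\chi_t}(s)=f_\chi(s+it)$. For compact $K\subset\CC_\theta$, subharmonicity and orthogonality give
\begin{equation}\label{eq:basic}
\EE\sup_{s\in K}\Big|\sum_\gamma b_\gamma\chi(\gamma)\gamma^{-s}\Big|^2\ll_{K,\theta}\sum_\gamma|b_\gamma|^2\gamma^{-2\theta}.
\end{equation}
The ergodic theorem shows that $\ZZ_f(w,I)=\EE N_{f_\chi}(w,I,1)$. In particular, $\ZZ_f(w,I)=0$ if and only if $f_\chi$ almost surely omits $w$ in the strip $\mre s\in I$.

The following lemma belongs to the standard theory of limit theorems (cf.\ \cite{Bag81,BJ48}). We include a proof because it is usually stated for particular functions.

\begin{lemma}\label{lem:transfer}
Suppose that $f$ has finite mean square in $\CC_\theta$, and let $I=(a,b)$ with $\theta<a<b<\infty$. Then
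\[\ZZ_f(w,I)\leq\varliminf_{T\to\infty}\frac{N_f(w,I,T)}{T}\leq\varlimsup_{T\to\infty}\frac{N_f(w,I,T)}{T}<\infty.\]
If $\sigma>\theta$, then the essential range of $f_\chi(\sigma)$ lies in the closure of $\{f(\sigma+it):t\in\mathbb{R}\}$.
\end{lemma}

\begin{proof}
Set $f^X(s)=\sum c_\gamma e^{-\gamma/X}\gamma^{-s}$. Let $K\subset\CC_\theta$ be a small closed disc. There is a pole-free line $\mre s=\sigma_1>\theta$ and some $\delta>0$ such that $\delta\leq\mre s-\sigma_1\leq1/2$ on $K$. Moving the contour in $f^X(s)=\frac{1}{2\pi i}\int f(s+u)\Gamma(u)X^u\,du$ to $\mre(s+u)=\sigma_1$, we find for $t\geq t_0$ that
\[\sup_{s\in K}|f(s+it)-f^X(s+it)|\ll X^{-\delta}\int_{\mathbb{R}}|f(\sigma_1+it+iv)|e^{-|v|}\,dv+O_X(e^{-t}).\]
The last term accounts for the poles of $f$. The mean of the right-hand side over $t_0\leq t\leq T$ is $O(X^{-\delta})+o(1)$ as $T\to\infty$. Now $f^X_\chi$ depends continuously on $\chi$, and $f^X_\chi\to f_\chi$ in mean square by \eqref{eq:basic}.

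It follows from equidistribution that $f(\cdot+it)$, with $t$ uniform in $[t_0,T]$, converges in distribution to $f_\chi$ on every compact set $K\subset\CC_\theta$. It also follows that $\sup_K|f(\cdot+it)|$ has bounded mean. The last assertion of the lemma is now clear.

Let $n(t)$ be the number of $w$-points of $f(\cdot+it)$ in the open rectangle $I\times(0,1)$. Then
\[\int_{t_0}^{T-1}n(t)\,dt\leq N_f(w,I,T)\leq\int_{t_0}^Tn(t)\,dt+O(1).\]
The number of $w$-points in an open set is lower semicontinuous, by Hurwitz's theorem, and this gives the lower bound. If $A$ is large, then $|f(A+it)-w|$ is bounded below, and the rectangle lies well inside a disc $K\subset\CC_\theta$ centered at $A$. Jensen's formula gives $n(t)\ll1+\log^+\sup_K|f(\cdot+it)|$, which proves the upper bound.
\end{proof}

Corollary~\ref{cor:itself} follows at once from Theorem~\ref{thm:picard} and Lemma~\ref{lem:transfer}.

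We next attach a variable to each prime. Let $q\in\mathbb{Z}[x]$ be the primitive minimal polynomial of $-\alpha$, with degree $d$ and leading coefficient $q_0>0$. Let $v_p(\gamma)$ be the exponent of the prime $p$ in the norm of $\gamma$ from $\mathbb{Q}(\alpha)$ to $\mathbb{Q}$. Each $v_p$ is a homomorphism into $\mathbb{Z}$. If $p>q_0$, then $v_p(n+\alpha)$ is the exponent of $p$ in the integer $q(n)$. Hence
\begin{equation}\label{eq:size}
v_p(\gamma)\geq0\quad(p>q_0),\qquad\prod_{p>q_0}p^{v_p(\gamma)}\ll\gamma^d,\qquad\gamma\in\Lambda.
\end{equation}
For a finite set $P$ of primes containing those up to $q_0$, let $\Lambda(P)$ be the set of $\gamma\in\Lambda$ with $v_p(\gamma)=0$ for all $p\notin P$. Since $|q(n)|$ takes each value at most $2d$ times, $\sum_{\gamma\in\Lambda(P)}\gamma^{-\varepsilon}<\infty$ for every $\varepsilon>0$.

\begin{definition}
Let $y\geq q_0$, let $\chi\in\Omega$, and let $z=(z_p)_{p>y}$ be a finitely supported sequence in $\overline{\DD}$. The corresponding \emph{$y$-section} of $f$ is
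\[f(\chi,z;s)=\sum_{\gamma\in\Lambda}c_\gamma\chi(\gamma)\Big(\prod_{p>y}z_p^{v_p(\gamma)}\Big)\gamma^{-s}.\]
\end{definition}

A section is supported on some $\Lambda(P)$. By the Cauchy--Schwarz inequality, it converges absolutely in $\CC_{\sS(f)}$. It is continuous in $\chi$, and for fixed support it is continuous in $z$ and analytic where $|z_p|<1$.

For an ordinary Dirichlet series $h$, let $H_M(u_1,\ldots,u_M)$ be the power series obtained by replacing $p_j^{-s}$ by $u_j$ for the first $M$ primes, and by $0$ for the others. Let $\Delta_M(\theta)$ be the polydisc $|u_j|\leq p_j^{-\theta}$. We use Bohr's theory \cite{Bohr13} in the following form (see \cite[Sec.~3]{HLS97}).

\begin{lemma}\label{lem:bohr}
If the series $H_M$ converge and are uniformly bounded on $\Delta_M(\theta)$, then $\sU(h)\leq\theta$. Conversely, if $\theta>\sU(h)$, then $|H_M|\leq\sup_{\CC_\theta}|h|$ on $\Delta_M(\theta)$.
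\end{lemma}

\section{Omitted values and winding numbers}\label{sec:winding}
Sections are conditional expectations of $f_\chi$, and there is no general reason for an average to omit the values omitted by the functions being averaged. The next theorem shows that sections nevertheless do. The integers $k_p$ in its proof are a counterpart of the order of a component of the complement of an amoeba \cite{FPT00}.

\begin{theorem}\label{thm:rigid}
\leavevmode
\begin{enumerate}
\item[(a)] Suppose that $\ZZ_f(0,I)=0$ for a non-empty open interval $I\subset(\sS(f),\infty)$. Then for all sufficiently large $y$, no $y$-section of $f$ has a zero with real part in $I$.
\item[(b)] Suppose that $|f_\chi(\sigma)|\geq r$ almost surely, where $\sigma>\sS(f)$ and $r>0$. Then for all sufficiently large $y$, every $y$-section of $f$ has modulus at least $r$ on the line $\mre s=\sigma$.
\end{enumerate}
\end{theorem}

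\begin{proof}
Let $Y$ be the strip in case (a) and the line in case (b). Let $\mathcal{O}$ be the set of analytic functions in $\CC_{\sS(f)}$ which have no zeros on $Y$ in case (a), and which have modulus at least $r$ on $Y$ in case (b). By Hurwitz's theorem, $\mathcal{O}\cup\{0\}$ is closed under locally uniform convergence. By hypothesis and the invariance of Haar measure under the flow, $f_\chi\in\mathcal{O}$ almost surely. Fix $\gamma_0$ with $c_{\gamma_0}\neq0$, and choose $y_0\geq q_0$ such that $v_p(\gamma_0)=0$ for all $p>y_0$.

\emph{Step 1: Rotating finitely many primes.} Let $Q$ be a finite set of primes greater than $y_0$. For a multi-index $j=(j_p)_{p\in Q}$, let $B_j(\chi;s)$ be the part of the series $f_\chi(s)$ in which $v_p(\gamma)=j_p$ for all $p\in Q$. By \eqref{eq:basic} and \eqref{eq:size}, for each compact $K\subset\CC_{\sS(f)}$ there is some $\varepsilon>0$ such that
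\begin{equation}\label{eq:Bj}
\EE\sup_{s\in K}|B_j(\chi;s)|\ll\prod_{p\in Q}p^{-\varepsilon j_p},
\end{equation}
uniformly in $Q$ and $j$. Almost surely, therefore,
\[f_\chi^z(s)=\sum_jz^jB_j(\chi;s)\]
is jointly analytic in a neighborhood of $\overline{\DD}^Q\times\CC_{\sS(f)}$. For large $\mre s$ it is an absolutely convergent Dirichlet series containing the term $c_{\gamma_0}\chi(\gamma_0)\gamma_0^{-s}$. Hence $f_\chi^z\not\equiv0$ for every $z$.

For fixed $z\in\TT^Q$ we have $f_\chi^z=f_{\chi^z}$, where the character $\chi^z=\chi\prod_{p\in Q}z_p^{v_p}$ is again Haar distributed. By Fubini's theorem, for almost every $\chi$ we have $f_\chi^z\in\mathcal{O}$ for almost every $z\in\TT^Q$. Since $\mathcal{O}\cup\{0\}$ is closed, we conclude that almost surely
\begin{equation}\label{eq:torus}
f_\chi^z\in\mathcal{O}\qquad\text{for every }z\in\TT^Q.
\end{equation}

\emph{Step 2: Winding numbers.} Take $Q=\{p\}$ and $s\in Y$. By \eqref{eq:torus}, the curve $\TT\ni z\mapsto f_\chi^z(s)$ has a winding number $k_p(\chi)$ about the origin. It is a measurable function of $\chi$, and it does not depend on $s$ because $Y$ is connected. Since $f^z_{\chi\chi_t}(s)=f^z_\chi(s+it)$, it is invariant under the flow. By ergodicity, it is almost surely equal to a constant $k_p$.

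Fix $s\in Y$ and set $R_p=\sum_{j\geq1}|B_j(\chi;s)|$. By \eqref{eq:Bj}, $\EE R_p\to0$ as $p\to\infty$. Since $f_\chi(s)\neq0$ almost surely, the event $|f_\chi(s)|>2R_p$ has positive probability for all large $p$. On this event $|B_0(\chi;s)|>R_p$, and the winding number is zero. After increasing $y_0$, we therefore have $k_p=0$ for all $p>y_0$.

\emph{Step 3: Filling in the polydisc.} Let $Q$ again be any finite set of primes greater than $y_0$. For almost every $\chi$ and every $s\in Y$, the map $z\mapsto f_\chi^z(s)$ sends $\TT^Q$ into $\CC\setminus\{0\}$. Its winding number in the variable $z_p$ is independent of the other variables, and it equals $k_p(\chi^z)=0$ for almost every $z$. Hence the image of every loop in $\TT^Q$ has winding number zero.

Any point $z\in\overline{\DD}^Q$ is the center of the analytic disc
\[\xi\longmapsto\Big(\frac{\xi+z_p}{1+\overline{z_p}\xi}\Big)_{p\in Q},\]
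whose boundary lies in $\TT^Q$. (A coordinate with $|z_p|=1$ is constant.) The argument principle shows that $f_\chi^z(s)\neq0$. In case (b), the maximum principle for the reciprocal then gives $|f_\chi^z(s)|\geq r$. Thus \eqref{eq:torus} holds almost surely for every $z\in\overline{\DD}^Q$.

\emph{Step 4: Removing the remaining primes.} Let $y\geq y_0$ and let $z=(z_p)_{p>y}$ be finitely supported. Apply Step 3 with $Q=\{p:y<p\leq x\}$, where $x$ lies beyond the support of $z$. The difference $f_\chi^z-f(\chi,z;\cdot)$ only involves those $\gamma$ for which $v_p(\gamma)>0$ for some $p>x$. By \eqref{eq:basic}, it almost surely tends to zero locally uniformly along a sequence $x\to\infty$. Hence $f(\chi,z;\cdot)\in\mathcal{O}\cup\{0\}$ for almost every $\chi$, and by continuity for every $\chi$. The term $\gamma_0$ shows that the section is not identically zero.
\end{proof}

\section{Factorization and the Picard theorem}\label{sec:picard}
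All Dirichlet series in this section are ordinary. Theorem~\ref{thm:factor} is related to Rudin's theorem that a zero variety in a polydisc which stays away from the torus is the zero variety of a bounded function (see \cite[Ch.~4]{Rud69}). Here we need bounds that do not depend on the dimension.

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Suppose that (ii) holds. Every $B_\chi$ is a locally uniform limit in $\CC_a$ of vertical translates of $B$, so it has no zeros in the strip. Almost surely $g_\chi$ is analytic in $\CC_a$ and $f_\chi=B_\chi e^{g_\chi}$. This gives (i).

Suppose that (i) holds. Take $y$ from Theorem~\ref{thm:rigid}~(a), and let $m$ be the number of primes up to $y$. For $M\geq m$ and $\sigma\in I$, the power series $F_M$ associated with $f$ has no zeros on
\[R_M(\sigma)=\big\{u\in\Delta_M(\sigma):|u_j|=p_j^{-\sigma}\text{ for }j\leq m\big\}.\]
The union $R_M$ of these sets over $\sigma\in I$ deformation retracts to an $m$-dimensional torus. Let $k_j\geq0$ be the winding number of $F_M$ in the variable $u_j$, $j\leq m$. It does not depend on $\sigma$ or $M$. Writing $u^k=u_1^{k_1}\cdots u_m^{k_m}$, we can choose continuous logarithms
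\[\ell_M=\log(u^{-k}F_M)\]
on $R_M$ which agree with each other when the extra variables vanish.

The function $\ell_M$ is analytic near each $R_M(\sigma)$, and so it has an absolutely convergent Laurent expansion there. The coefficients do not depend on $\sigma$ or $M$, and only $u_1,\ldots,u_m$ occur with negative exponents. Let $G_M$ be the part of the expansion with no negative exponents. It converges absolutely on $\Delta_M(\sigma)$ for every $\sigma\in I$. The power series $G_M$ are associated with a single formal Dirichlet series $g(s)=\sum b_nn^{-s}$. We define $B=fe^{-g}$, so that $B_M=F_Me^{-G_M}$.

Fix $\sigma\in I$ and $\varepsilon>0$. In what follows, $C$ denotes constants that do not depend on $M$. If all variables except $u_j$, $j\leq m$, are fixed in $R_M(\sigma)$, then $F_M$ has $k_j$ zeros $\zeta_1,\ldots,\zeta_{k_j}$ in the disc $|u_j|<p_j^{-\sigma}$. The part of $\ell_M$ with negative powers of $u_j$ is then
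\[\sum_{i=1}^{k_j}\log\Big(1-\frac{\zeta_i}{u_j}\Big),\]
whose $L^2$-norm on the circle $|u_j|=p_j^{-\sigma}$ is at most $k_j\pi/\sqrt6$. Every monomial of $\ell_M-G_M$ has a negative exponent in one of the first $m$ variables. For each fixed value of $(u_{m+1},\ldots,u_M)$, the $L^2$-norm of $\ell_M-G_M$ over the remaining torus is therefore at most $2\sum k_j$. Since
\[\log|B_M|=\log|u^k|+\mre(\ell_M-G_M)\qquad\text{on }R_M(\sigma),\]
the mean of $\big|\log|B_M|\big|$ over this torus is at most $C$.

The function $\log|B_M|$ is plurisubharmonic. Estimating it by its Poisson integral in the first $m$ variables, we obtain $|B_M|\leq C$ on $\Delta_M(\sigma+\varepsilon)$. Lemma~\ref{lem:bohr} shows that $\sU(B)\leq\sigma+\varepsilon$, and hence that $\sU(B)\leq a$. The functions $B_M(p_1^{-s},\ldots,p_M^{-s})$ have no zeros in the strip and converge to $B\not\equiv0$ locally uniformly. Hence $B$ has no zeros there.

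It remains to estimate $g$. All norms and means are now taken over the distinguished boundary of $\Delta_M(\sigma)$. We have $\mre G_M=\log|F_M|-\log|B_M|$ and $\|F_M\|_2\leq C$, so the positive part of $\mre G_M$ has mean at most $C$. The mean of $\mre G_M$ is $\mre b_1$, and therefore $\|\mre G_M\|_1\leq C$. For $r\geq1$, the homogeneous part of $G_M$ of degree $r$ equals
\[\frac{1}{\pi}\int_0^{2\pi}e^{-ir\theta}\,\mre G_M(e^{i\theta}u)\,d\theta,\]
so its $L^1$-norm is at most $C$, uniformly in $r$.

Helson's inequality \cite{Hel06} states that $\sum|a_n|^2/\tau(n)\leq\|\sum a_nn^{-s}\|_{\mathscr{H}^1}^2$, where $\tau$ is the divisor function. It shows that the sum of $|b_n|^2n^{-2\sigma}/\tau(n)$, over the integers with exactly $r$ prime factors counted with multiplicity, is at most $C$. Such integers satisfy $n\geq2^r$, and $\tau(n)\ll n^\varepsilon$. Summing over $r$, we get $\sum|b_n|^2n^{-2\sigma-2\varepsilon}<\infty$. Hence $\sS(g)\leq a$.
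\end{proof}

The use of Schottky's theorem in the next lemma follows Brevig and Kouroupis \cite{BK24}, who apply it in the variable $s$. We apply it in the prime variables.

\begin{lemma}\label{lem:schottky}
Let $w_1\neq w_2$, and let $\delta\geq0$ and $\sigma-\delta>\sS(f)$. Suppose that for all sufficiently large $y$ and every $\chi$, there is a radius $0\leq\rho\leq\delta$ such that no $y$-section $f(\chi,z;\cdot)$ takes the value $w_1$ or $w_2$ on $|s-\sigma|=\rho$. Then $\sU(f)\leq\sigma$.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$, and fix a sufficiently large $y\geq2^{1/\varepsilon}$. Suppose that $|z_p|\leq1/2$ for all $p>y$. For $|s-\sigma|=\rho$, the function $\xi\mapsto f(\chi,2\xi z;s)$ omits $w_1$ and $w_2$ in $\DD$. Its value at $\xi=0$ is bounded, uniformly in $\chi$ and $|s-\sigma|\leq\delta$. Schottky's theorem gives $|f(\chi,z;s)|\leq C$, where $C$ does not depend on $\chi$, $z$ or $s$. By the maximum principle in $s$, we have $|f(\chi,z;\sigma)|\leq C$.

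We now use the maximum principle in the variables corresponding to the primes $p\leq y$. Since $p^{-\varepsilon}\leq1/2$ for $p>y$, we obtain $|F_M|\leq C$ on $\Delta_M(\sigma+\varepsilon)$ for every $M$. Lemma~\ref{lem:bohr} gives $\sU(f)\leq\sigma+\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:picard}]
If $f_\chi(\sigma)$ almost surely avoids a disc centered at $w$, then so do the $y$-sections of $f$ at $\sigma$ for large $y$, by Theorem~\ref{thm:rigid}~(b) applied to $f-w$. Lemma~\ref{lem:schottky} with $\delta=0$ gives $\sU(f)\leq\sigma$. This proves (ii).

Suppose that (i) fails for two values $w_1\neq w_2$, possibly on different intervals. By Theorem~\ref{thm:factor}, there is some $a$ with $\sS(f)\leq a<\sU(f)$ such that
\[f-w_i=B^{(i)}e^{g^{(i)}},\qquad\sU(B^{(i)})\leq a,\quad\sS(g^{(i)})\leq a,\qquad i=1,2.\]
Choose $a<\sigma<\sU(f)$ and set $\delta=(\sigma-a)/2$. For each $\chi$ there is a circle $|s-\sigma|=\rho\leq\delta$ on which neither $B^{(1)}_\chi$ nor $B^{(2)}_\chi$ vanishes. These functions depend continuously on $\chi$. By the compactness of $\TT^\infty$, the circles can be chosen so that $|B^{(i)}_\chi|\geq c$ on them, with $c>0$ independent of $\chi$.

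Approximate $B^{(i)}$ uniformly in $\CC_{a+\delta/2}$ by a Dirichlet polynomial. The $y$-sections of a polynomial are its vertical limits once $y$ is large. By the second part of Lemma~\ref{lem:bohr}, it follows that
\[|B^{(i)}(\chi,z;s)-B^{(i)}_\chi(s)|<c\]
for all large $y$, all $\chi$ and $z$, and $|s-\sigma|\leq\delta$. Taking sections respects products and exponentials, so
\[f(\chi,z;s)-w_i=B^{(i)}(\chi,z;s)\,e^{g^{(i)}(\chi,z;s)}\neq0\]
on the circle chosen for $\chi$. Lemma~\ref{lem:schottky} yields the contradiction $\sU(f)\leq\sigma$.
\end{proof}

\section{Series without an exceptional value}\label{sec:noexception}
The Lerch zeta function has finite mean square in $\CC_{1/2}$ (see \cite[Ch.~3]{LG02}). By Theorem~\ref{thm:rigid} and Lemma~\ref{lem:transfer}, Theorem~\ref{thm:lerch} will follow once we find, for each $1/2<\sigma<1$ and each large $y$, a $y$-section of the relevant series which vanishes at $\sigma$.

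Our tool is the Borel--Carath\'eodory inequality. If $h(\xi)=\sum_{j\geq1}h_j\xi^j$ satisfies $\mre h\leq L$ in $\DD$, then $|h_j|\leq2L$ for every $j$. We need the following consequence in several variables.

\begin{lemma}\label{lem:caratheodory}
Let $G$ be continuous on $\overline{\DD}^S$ and analytic inside, where $1\leq|S|\leq N$. Suppose that $0<|G|\leq M$ with $M\geq1$. Let $G_n$ be the restriction of $G$ to the $n$th coordinate disc, and set $W=\max(1,\max_n\sup|G_n|)$. Then
\[\sum_{n\in S}\sup_{|\xi|\leq1/2}|G_n(\xi)-G(0)|\leq2W\big(1+\log(MN^3)\big).\]
\end{lemma}

\begin{proof}
If $|G(0)|<N^{-3}$, then Harnack's inequality for $\log(W/|G_n|)$ shows that $|G_n(\xi)|\leq W^{2/3}|G(0)|^{1/3}\leq W/N$ for $|\xi|\leq1/2$. The sum is then at most $2W$.

Otherwise, $h=\log(G/G(0))$ satisfies $\mre h\leq L=\log(MN^3)$. Applying the Borel--Carath\'eodory inequality to $\xi\mapsto h(\xi u)$, we see that the homogeneous part of $h$ of degree $j$ is bounded by $2L$. Multiply each variable by an independent random $j$th root of unity and take the average. Only the pure powers $u_n^j$ survive, so their coefficients $h_{n,j}$ satisfy $\sum_n|h_{n,j}|\leq2L$. If $h_n$ is the restriction of $h$ to the $n$th coordinate disc, it follows that
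\[\sum_{n\in S}\sup_{|\xi|\leq1/2}|h_n(\xi)|\leq\sum_{j\geq1}2^{-j}\cdot2L=2L.\]
Finally, $|G_n-G(0)|=|G(0)||e^{h_n}-1|\leq|h_n|\max(|G(0)|,|G_n|)\leq W|h_n|$.
\end{proof}

We also require two arithmetic facts. Let $\alpha$ be an algebraic irrational, so that $d\geq2$, and let $\varrho(k)$ be the number of roots of $q$ modulo $k$. It is classical (see \cite{Nag21}) that $\varrho$ is multiplicative, that $\varrho(p)\leq d$, that $\varrho$ is bounded on prime powers, and that
\[\sum_{p\leq N}\varrho(p)\frac{\log p}{p}=\log N+O(1).\]
Part (i) of the next lemma is Chebyshev's argument. The idea of exploiting the large prime factors of $n+\alpha$ is due to Cassels \cite{Cas61}. Implied constants may depend on $\alpha$, $\sigma$ and the coefficients of the series, but not on $N$.

\begin{lemma}\label{lem:arithmetic}
Let $1/2<\sigma<1$ and let $N$ be a large integer.
\begin{enumerate}
\item[(i)] There is a set $S$ of $\gg N$ integers in $(N,2N]$ such that each $q(n)$, $n\in S$, has a prime factor $p_n>N$ which divides no other $q(n')$, $n'\in S$.
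\item[(ii)] If $P$ consists of the primes up to $N$ and the prime factors of $q(n)$, $n\in S$, then
\[\log\sum_{\gamma\in\Lambda(P)}\gamma^{-\sigma}\ll\frac{N^{1-\sigma}}{(\log N)^\sigma}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The sum of $\log|q(n)|$ over $N<n\leq2N$ is $dN\log N+O(N)$. The primes up to $N$ contribute at most
\[\sum_{p\leq N}\log p\sum_{p^k\ll N^d}\varrho(p^k)\Big(\frac{N}{p^k}+1\Big)=N\log N+O(N).\]
Since $d\geq2$, at least $N/3$ of the numbers $q(n)$ have a prime factor greater than $N$. Each $q(n)$ is less than $Y=N^{d+1}$ in modulus, and so it has at most $d$ such factors, counted with multiplicity. Each prime greater than $N$ divides at most $d$ of the numbers $q(n)$. A greedy choice now gives $S$ with $|S|\geq N/(3d^2)$.

The set $P$ has at most $(d+1)N$ elements. Comparing it with the smallest primes, we get
\begin{equation}\label{eq:primesum}
\sum_{p\in P}p^{-\sigma}\ll N^{1-\sigma}(\log N)^{-\sigma}.
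\end{equation}
Set $\kappa=\sigma-1/\log Y$, and let $Z=\sum\varrho(k)k^{-\kappa}$, summed over the integers $k$ composed of primes in $P$. Since $p^{-\kappa}\leq ep^{-\sigma}$ for $p\in P$, we have $\log Z\ll\sum_{p\in P}p^{-\sigma}$.

Let $x\geq x_0(\alpha)$. If $x<n\leq2x$ and $n+\alpha\in\Lambda(P)$, then $|q(n)|>x$, and so $q(n)$ has a divisor $k\in(x/Y,x]$ composed of primes in $P$. The number of such $n$ is at most
\[\sum_{x/Y<k\leq x}2\varrho(k)\frac{x}{k}\leq2Yx^\kappa Z,\]
where $k$ is restricted in the same way. Summing over dyadic $x$, we find that $\sum_{\gamma\in\Lambda(P)}\gamma^{-\sigma}\ll YZ\log Y$. Together with \eqref{eq:primesum}, this proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lerch} for irrational $\alpha$]
Write $L(\lambda,\alpha,s)-w=\sum_{\gamma\in\Lambda}c_\gamma\gamma^{-s}$, so that $c_1=-w$ and $|c_{n+\alpha}|=1$. Fix $1/2<\sigma<1$ and $y$, and suppose that no $y$-section of this series vanishes at $\sigma$. Let $N>y$ be large, and take $S$, $p_n$ and $P$ from Lemma~\ref{lem:arithmetic}.

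For $\chi\in\Omega$ and $u\in\overline{\DD}^S$, let $G(u)$ be the value at $\sigma$ of the section with $z_{p_n}=u_n$ for $n\in S$, with $z_p=1$ for the other primes $p>y$ in $P$, and with $z_p=0$ for $p\notin P$. Then $0<|G|\leq M$, where $M\geq1$ does not depend on $\chi$ and
\[\log M\ll N^{1-\sigma}(\log N)^{-\sigma}.\]
Write $G_n(\xi)=G(0)+\sum_{j\geq1}A_{n,j}\xi^j$. Here $A_{n,j}$ is the sum of $c_\gamma\chi(\gamma)\gamma^{-\sigma}$ over those $\gamma\in\Lambda(P)$ for which $v_{p_n}(\gamma)=j$ and $v_{p_{n'}}(\gamma)=0$ for all other $n'\in S$.

We first estimate the quantity $W$ of Lemma~\ref{lem:caratheodory}. By the Cauchy--Schwarz inequality,
\[W\leq1+|G(0)|+\Big(2\sum_{n\in S}\sum_{j\geq1}j^2|A_{n,j}|^2\Big)^{1/2}.\]
Each $\gamma$ occurs in at most one $A_{n,j}$, and then $j\ll\log(2+\gamma)$ by \eqref{eq:size}. Orthogonality and $\sigma>1/2$ therefore give $\EE W\ll1$.

Next, let $j_n=v_{p_n}(n+\alpha)$, so that $1\leq j_n\leq d$. By the choice of $S$, the term $\gamma=n+\alpha$ occurs in $A_{n,j_n}$. The $L^1$-norm of a function on $\Omega$ dominates each of its Fourier coefficients, and so $\EE|A_{n,j_n}|\geq(n+\alpha)^{-\sigma}$. Cauchy's estimate and Lemma~\ref{lem:caratheodory} now give
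\[N^{1-\sigma}\ll\sum_{n\in S}\EE|A_{n,j_n}|\leq2^{d+1}\big(1+\log(MN^3)\big)\,\EE W\ll\frac{N^{1-\sigma}}{(\log N)^\sigma}.\]
This is impossible for large $N$.
\end{proof}

No information about multiplicative relations among the numbers $n+\alpha$ was used. For rational $\alpha$ we turn to a criterion for ordinary Dirichlet series.

\begin{lemma}\label{lem:bilinear}
Let $f(s)=\sum c_nn^{-s}$ have bounded coefficients. Suppose that along some sequence $X\to\infty$ we have $\sum_{X<p\leq2X}|c_p|\gg X/\log X$ and, for each fixed $m$,
\begin{equation}\label{eq:typeII}
\sup_{|u_p|\leq1}\Big|\sum_{X<p,p'\leq2X}c_{mpp'}u_pu_{p'}\Big|=o\Big(\frac{X^2}{(\log X)^2}\Big).
\end{equation}
Then for every $1/2<\sigma<1$ and every $y$, some $y$-section of $f$ vanishes at $\sigma$.
\end{lemma}

\begin{proof}
Suppose not. By compactness, $G_0=f(\chi,0;\sigma)$ satisfies $|G_0|\asymp1$, uniformly in $\chi$. Let $z$ be supported on the primes in $(X,2X]$, and set
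\[\Pi=\sum_{X<p\leq2X}p^{-\sigma}\asymp\frac{X^{1-\sigma}}{\log X}.\]
The function $f(\chi,\xi z;\sigma)=G_0+G_1\xi+G_2\xi^2+\cdots$ has no zeros in $\DD$. It is $O(e^{2\Pi})$, by comparison with an Euler product. The Borel--Carath\'eodory inequality for the second coefficient of its logarithm gives $|G_2/G_0-G_1^2/(2G_0^2)|\ll\Pi$, and therefore
\begin{equation}\label{eq:second}
|G_1|^2\ll|G_2|+\Pi.
\end{equation}
Write $u_p=z_p\chi(p)p^{-\sigma}$, and let $m$ run over the integers composed of primes up to $y$. Then
\[G_1=\sum_pu_p\sum_m\frac{c_{mp}\chi(m)}{m^\sigma},\qquad G_2=\frac12\sum_m\frac{\chi(m)}{m^\sigma}\Big(\sum_{p,p'}c_{mpp'}u_pu_{p'}+\sum_pc_{mp^2}u_p^2\Big).\]
By \eqref{eq:typeII} and dominated convergence, $G_2=o(\Pi^2)$, uniformly in $\chi$ and $z$. The modulus of the inner sum in $G_1$ has expectation at least $|c_p|$. We can therefore choose $\chi$, and then $z$, so that $G_1\geq\sum|c_p|p^{-\sigma}\gg\Pi$. This contradicts \eqref{eq:second}, since $\Pi\to\infty$.
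\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lerch} for rational $\alpha$]
Now $\lambda$ is irrational. Write $\alpha=r/k$ in lowest terms, and consider the ordinary Dirichlet series
\[k^{-s}\big(L(\lambda,\alpha,s)-w\big)=\sum_{n\geq1}c_nn^{-s}.\]
For $n>k$, we have $c_n=e^{2\pi i\lambda(n-r)/k}$ if $n\equiv r\pmod k$, and $c_n=0$ otherwise. It suffices to verify the hypotheses of Lemma~\ref{lem:bilinear}. The first follows from the prime number theorem for arithmetic progressions.

For $n>k$, the sequence $c_n$ is a linear combination of the $k$ exponentials $e^{2\pi i\beta n}$ with $k\beta\equiv\lambda\pmod1$. Let $X$ run over the denominators of the convergents of $\lambda$, and let $\|\cdot\|$ denote the distance to the nearest integer. We use the Cauchy--Schwarz inequality, extend the outer sum to all integers in $(X,2X]$, and note that $\|\beta l\|\geq\|\lambda l\|/k$. This gives
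\[\Big|\sum_{X<p,p'\leq2X}e^{2\pi i\beta mpp'}u_pu_{p'}\Big|^2\ll_kX^2\sum_{|l|\leq mX}\min\big(X,\|\lambda l\|^{-1}\big)\ll_{k,m}X^3\log X.\]
The last step is the standard estimate for such sums (see \cite[Ch.~13]{IK04}). Hence \eqref{eq:typeII} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:combination}]
Suppose that $\ZZ_f(0,(a,b))=0$. Choose $y$ so large that Theorem~\ref{thm:rigid}~(a) applies, that the polynomials $P_j$ only involve primes up to $y$, and that no non-empty subsum of the $y$-sections $H_j(s)=(P_jL_j)(1,0;s)$ vanishes identically. Fix $s_0$ with $\mre s_0=a$ at which none of these subsums vanishes.

Let $z$ be finitely supported on the primes greater than $X$. Since $a>1/2$, multiplicativity gives
\[f(1,\xi z;s_0)=\sum_{j=1}^rH_j(s_0)\exp\big(\xi\beta_j+o(1)\big),\qquad\beta_j=\sum_pc_j(p)z_pp^{-s_0},\]
as $X\to\infty$, uniformly in $z$ and $\xi\in\DD$. The left-hand side is non-zero at $\xi=0$. Letting $s\to s_0$ from within the strip, we see from Hurwitz's theorem that it has no zeros in $\DD$.

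By hypothesis, we can choose $z$ so that $D=\max_{i,j}|\beta_i-\beta_j|\geq X$. Along a sequence $X\to\infty$, the numbers $(\beta_j-\beta_1)/D$ converge to limits $\eta_j$ which are not all equal, and
\[e^{-\beta_1\xi/D}f(1,\xi z/D;s_0)\longrightarrow\sum_{j=1}^rH_j(s_0)e^{\eta_j\xi}\]
locally uniformly in $\CC$. The limit is non-zero at $\xi=0$, and so it is an entire function of exponential type without zeros. It must then be a constant multiple of a single exponential. However, it has at least two distinct exponents, and their coefficients are non-zero by the choice of $s_0$. This is a contradiction.
\end{proof}

\begin{remark}
Every $f$ in Theorem~\ref{thm:combination} converges absolutely in $\CC_1$. If the hypothesis holds with $a=1$, then Lemma~\ref{lem:transfer} gives $\gg T$ zeros of $f$ itself in every strip $1<\mre s<1+\delta$. For $a<1$, the corresponding conclusion holds wherever $f$ has finite mean square.
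\end{remark}

\section{Concluding remarks and further work}\label{sec:further}

\subsection{Universality}
Theorem~\ref{thm:lerch} gives the consequences of Gonek's conjecture for $w$-points and for values on vertical lines. It does not prove the conjecture itself. The argument of Section~\ref{sec:winding} uses that the complement of a point or a disc in $\CC$ is not simply connected, and it has no evident analogue for the complement of a ball in a space of analytic functions.

\begin{problem}
Describe the support of the distribution of $f_\chi$, as a random analytic function in the strip $\sS(f)<\mre s<\sU(f)$, for a general Dirichlet series $f$.
\end{problem}

\subsection{Euler products}
By Lemma~\ref{lem:transfer} and Theorem~\ref{thm:factor}, a Dirichlet series with finite mean square and $o(T)$ zeros in some strip has a factorization $Be^g$. The series $g$ need not be supported on the prime powers, since any $g$ with a small enough abscissa $\sS(g)$ produces an exceptional value. It is natural to ask whether a functional equation removes this freedom.

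\begin{problem}
Suppose that $f$ belongs to the extended Selberg class, and that $f=Be^g$ with $\sU(B)\leq1/2$ and $\sS(g)\leq1/2$. Can the factorization be chosen so that $g$ is supported on the prime powers?
\end{problem}

\end{document}
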